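# Nonlinear stability of the Lamb–Chaplygin dipole without symmetry, over many revolutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We perturb the Lamb–Chaplygin dipole in the plane by vorticity of size $\varepsilon$ in $L^1\cap L^2$, with no symmetry, sign or moment condition. Up to logarithms, the Euler solution stays within $\varepsilon N(t)$ of a rigid motion of the dipole, where $N(t)$ counts its changes of direction. This estimate has no time limit as long as $N\ll\varepsilon^{-1/4}$. We also find the law by which the dipole turns, and deduce unconditional stability up to times $\varepsilon^{-5/4+o(1)}$. One revolution typically takes time $\varepsilon^{-1}$. For odd perturbations of arbitrary sign we obtain stability for all time, with an almost linear rate.

## 1. The problem and the results

Consider the planar Euler equation
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=K*\omega,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2},\qquad x^\perp=(-x_2,x_1).$$
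For $\omega_0\in L^1\cap L^\infty$, Yudovich's theorem [12] gives a unique global solution. Its velocity is bounded and continuous, $\omega$ is continuous in time with values in $L^2$, and $\omega$ is transported by a flow $Y_t$ of area-preserving homeomorphisms.

Let $B$ be the open unit disc, $(r,\alpha)$ polar coordinates, and $k$ the first positive zero of the Bessel function $J_1$. Set
$$\Psi=\begin{cases}-\dfrac{2J_1(kr)}{kJ_0(k)}\sin\alpha,&r\le1,\\[2mm]-(r-r^{-1})\sin\alpha,&r\ge1,\end{cases}\qquad\qquad \bar\omega=k^2\Psi\,\mathbf 1_B .$$
The Lamb–Chaplygin dipole is the travelling wave $\bar\omega(x-te_1)$.

### Previous results

Write (O) for oddness in $x_2$, and (N) for nonnegativity in the upper half-plane.

- Abe and Choi [1] proved orbital stability under (O), (N) and finite mass. Abe, Choi and Jeong [2] removed the mass condition and asked for which disturbances the dipole is stable.
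- Li, Song and Zhou [7] proved a linear stability bound for the nonlinear flow under (O) and (N). They also proved spectral stability without these conditions.
- Abe, Choi, Jeong and Qin [3] removed (N) while keeping (O). Their theorem is stated without a rate and requires $\int_{|x|>1}|x||\omega_0|$ to be small.
- Numero and Ventura [8] proved that the linearized flow grows at most quadratically. They observed that $\bar\omega+c\mathbf 1_B$ moves rigidly along a circle, and suggested that general solutions may drift along the family of dipoles without leaving it.
- Wang [9] proved stability without symmetry for the truncated dipole in a disc with a rigid wall.

Nonlinear stability in the plane without (O) is described as open in [3, 7, 8]. I know of no earlier nonlinear result for general perturbations beyond continuous dependence on the data.

### New results

Fix $p\in(2,\infty]$ and $A>0$. The positive constants $c,C,\varepsilon_0$ depend only on $p$ and $A$. Throughout, we assume
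$$\omega_0\in L^1\cap L^\infty,\qquad \|\omega_0-\bar\omega\|_1+\|\omega_0-\bar\omega\|_2\le\varepsilon\le\varepsilon_0,\qquad \|\omega_0\|_p\le A, \tag{1.1}$$
and we put
$$\ell=\log(1/\varepsilon),\qquad \Gamma=\int_B\omega_0 .$$

Let $R_\theta$ denote rotation by $\theta$. Given a continuous angle $\theta(t)$, call a compact time interval a *window* if $\theta$ oscillates by at most $1/10$ on it. Let $N(t)\ge1$ be the least number of windows into which $[0,t]$ can be divided.

**Theorem 1.** Assume (1.1). There are $T\in(0,\infty]$ and $C^1$ functions $X:[0,T)\to\mathbb R^2$ and $\theta:[0,T)\to\mathbb R$, vanishing at $0$, such that
$$\eta(t,z)=\omega\big(t,X(t)+R_{\theta(t)}z\big)-\bar\omega(z)$$
has the following properties for $t<T$.

**(a) Stability.**
$$\|\eta(t)\|_1+\|\eta(t)\|_2\le C\varepsilon\sqrt\ell\,N(t),\qquad |X'(t)-R_{\theta(t)}e_1|\le C\varepsilon\ell N(t).$$

**(b) Turning law.**
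$$\Big|\theta(t)-\frac{\Gamma t}{2\pi}\Big|\le C\ell\Big(\varepsilon N(t)+\big(\varepsilon N(t)\big)^{4/3}t\Big).$$

**(c) Slow turning.** $N(t)\le C(1+\varepsilon t)$.

**(d) Continuation.** If $T<\infty$, then $N(t)\ge c\,\varepsilon^{-1/4}\ell^{-3/4}$ for $t$ close to $T$.

**Corollary 2 (arbitrary perturbations).** Under (1.1),
$$\|\eta(t)\|_1+\|\eta(t)\|_2\le C\varepsilon\sqrt\ell\,(1+\varepsilon t)\le C\varepsilon^{3/4}\qquad\text{for }0\le t\le c\,\varepsilon^{-5/4}\ell^{-3/4}.$$
If $\Gamma=0$, the bound $C\varepsilon\sqrt\ell$ holds for $0\le t\le c\,\varepsilon^{-4/3}\ell^{-1}$.

**Corollary 3 (motion on circles).** Fix $\zeta\in L^1\cap L^\infty$ with $\gamma=\int_B\zeta\ne0$, and let $\omega_0=\bar\omega+s\zeta$. As $s\downarrow0$,
$$\theta(t/s)\to\frac{\gamma t}{2\pi},\qquad sX(t/s)\to\frac{2\pi}{\gamma}\Big(\sin\frac{\gamma t}{2\pi},\,1-\cos\frac{\gamma t}{2\pi}\Big),\qquad \|\eta(t/s)\|_2\to0,$$
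locally uniformly in $t\ge0$.

Thus every such direction $\zeta$ is unstable modulo translations alone, and the rotations in Theorem 1 are necessary.

**Corollary 4 (odd perturbations, all time).** If (1.1) holds and $\omega_0$ is odd in $x_2$, then for all $t\ge0$,
$$\|\omega(t,\cdot+X_1(t)e_1)-\bar\omega\|_{L^1\cap L^2}\le C\varepsilon\sqrt\ell,\qquad |X_1'(t)-1|\le C\varepsilon\ell .$$

This removes the moment hypothesis from the $L^1\cap L^2$ stability theorem of [3]. The rate is optimal up to $\sqrt\ell$.

**What is not proved.** I do not prove stability for all time for every non-symmetric perturbation. A turning dipole can meet its own wake repeatedly, and the estimate allows a loss at each meeting. Theorem 1 shows that any instability modulo rigid motions requires at least $\varepsilon^{-1/4+o(1)}$ changes of direction.

### The method

The starting point is the proof by Cao, Wang and Zuo [6] of the stability of degree-2 Rossby–Haurwitz waves on the sphere. They subtract from the energy the square of the conserved first moments. The resulting functional confines the solution near a five-dimensional eigenspace. The quadratic and cubic Casimirs then single out the symmetry orbit inside that space. The use of higher Casimirs goes back to [11].

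The dipole has the same structure, with the Euclidean group in place of $SO(3)$ (§2). The additional difficulty is that the first variation does not vanish outside $B$, and has no sign there. We localize the functional and express its change as a sum over fluid particles (§5). Only a small mass of vorticity contributes (§3), and each particle contributes little during a window, however long the window is (§4).

We also use Burton's "follower" [5] and modulation in the manner of Weinstein [10]. Related Bessel computations appear in [7, 8], and [7] uses a quadratic impulse correction in the odd class. Particle tracking near the dipole is used in [3, 4].

## 2. A Euclidean-invariant energy

Let $G=-\frac1{2\pi}\log|x|$. The function $\Psi$ is $C^1$, it satisfies $-\Delta\Psi=\bar\omega$, and $\Psi+x_2=x_2/r^2$ outside $B$. Hence $G*\bar\omega=\Psi+x_2$. Oddness and the far-field expansion give
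$$\int\bar\omega=\int|x|^2\bar\omega=0,\qquad \int x\,\bar\omega=2\pi e_2. \tag{2.1}$$

The velocity in the travelling frame is $U=K*\bar\omega-e_1=(\partial_2\Psi,-\partial_1\Psi)$. It satisfies $U\cdot\nabla\Psi=U\cdot\nabla\bar\omega=0$. Identify $\mathbb R^2$ with $\mathbb C$ and put $F(z)=z+1/z$. Then
$$\Psi=-\operatorname{Im}F,\qquad U=-\overline{F'},\qquad |K*\bar\omega|=|z|^{-2}\qquad\text{for }|z|\ge1. \tag{2.2}$$

For $r\le4$ we have $|\Psi|\ge c\,r|1-r||\sin\alpha|$. Integrating first in $\alpha$ gives
$$\big|\{|x|\le4:\ |\Psi|\le s\}\big|\le Cs\log(1/s),\qquad 0<s<\tfrac12. \tag{2.3}$$

For compactly supported $f\in L^2$, define
$$\mathcal G(x)=G(x)+\frac{|x|^2}{4\pi},\qquad \Phi_f=\mathcal G*f,\qquad H(f)=\int f\,\Phi_f .$$
The coefficient of $|x|^2$ is chosen so that, by (2.1),
$$\Phi_{\bar\omega}=\Psi. \tag{2.4}$$

If $f$ is also bounded, then
$$\int f\,\nabla\Phi_f=0,\qquad \int f\,x^\perp\cdot\nabla\Phi_f=0,\qquad \int f\,(K*f)\cdot\nabla\Phi_f=0. \tag{2.5}$$
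The first two identities follow by symmetrization, since $\mathcal G$ is radial. For the third, $K*f$ is pointwise orthogonal to $\nabla G*f$. The rest of $\nabla\Phi_f$ is a multiple of $x$ plus a constant vector, and symmetrization gives $\int f\,K*f=0$ and $\int f\,x\cdot(K*f)=0$.

Let $L^2_0(B)$ be the space of mean-zero functions in $L^2(B)$, extended by zero. Let $\mathbb E\subset L_0^2(B)$ be spanned by
$$J_0(kr),\quad J_1(kr)\cos\alpha,\quad J_1(kr)\sin\alpha,\quad J_2(kr)\cos2\alpha,\quad J_2(kr)\sin2\alpha .$$

**Lemma 5.** For $f\in L_0^2(B)$,
$$k^{-2}\|f\|_2^2-H(f)\ge c\operatorname{dist}(f,\mathbb E)^2 .$$

*Proof.* On $L^2_0(B)$, the form $H$ is represented by the compact self-adjoint operator $f\mapsto\Phi_f|_B-\frac1\pi\int_B\Phi_f$. This operator commutes with rotations.

Let $f$ be an eigenfunction in the angular mode $e^{\pm in\alpha}$, $n\ge0$, with positive eigenvalue $\kappa^{-2}$. Since $\int f=0$, the function $|x|^2*f$ is affine. Thus $-\Delta f=\kappa^2f$ in $B$, and $f$ is a multiple of $J_n(\kappa r)e^{\pm in\alpha}$.

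- If $n=0$, the condition $\int f=0$ gives $J_1(\kappa)=0$.
- If $n=1$, put $m=\int xf$. Outside $B$ we have $\Phi_f=\frac{m\cdot x}{2\pi}(r^{-2}-1)$. So $f=\kappa^2\Phi_f$ vanishes on $\partial B$, and $J_1(\kappa)=0$.
- If $n\ge2$, then $\Phi_f=G*f$ is a multiple of $r^{-n}e^{\pm in\alpha}$ outside $B$. Matching first derivatives gives $0=\kappa J_n'(\kappa)+nJ_n(\kappa)=\kappa J_{n-1}(\kappa)$.

The first positive zero of $J_n$ is strictly increasing in $n$. Hence every eigenvalue is at most $k^{-2}$, and the eigenspace of $k^{-2}$ lies in $\mathbb E$. Compactness gives a gap below $k^{-2}$. ∎

Put $D_1=\partial_1$, $D_2=\partial_2$ and $D_3=x^\perp\cdot\nabla$. The function $\bar\omega$ is Lipschitz on $\mathbb R^2$. By the Bessel recurrences, $D_1\bar\omega$, $D_2\bar\omega$, $D_3\bar\omega$ are, in $B$, nonzero multiples of
$$J_2(kr)\sin2\alpha,\qquad J_0(kr)+J_2(kr)\cos2\alpha,\qquad J_1(kr)\cos\alpha .$$
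Together with $\bar\omega$ and $J_0(kr)$, they form a basis of $\mathbb E$.

Fix $Z_1,Z_2,Z_3\in C_c^\infty(B)$ such that $(\langle Z_i,D_j\bar\omega\rangle)_{i,j}$ is the identity matrix. By taking odd and even parts, we may assume that $Z_1$ is odd in $x_2$ and that $Z_2,Z_3$ are even. Put $Z_4=\bar\omega$ and $Z_5=\bar\omega^2$.

**Lemma 6.** For $f\in L^2_0(B)$,
$$\|f\|_2^2\le C\big(k^{-2}\|f\|_2^2-H(f)\big)+C\sum_{i=1}^5\langle f,Z_i\rangle^2 .$$

*Proof.* By Lemma 5, it suffices to show that an element of $\mathbb E$ orthogonal to every $Z_i$ is zero. Write it as
$$f=\sum_{j=1}^3c_jD_j\bar\omega+c_4\bar\omega+c_5J_0(kr).$$
Each $D_j\bar\omega$ is orthogonal to $\bar\omega$ and to $\bar\omega^2$, because $D_j$ is a divergence-free vector field. Testing with $\bar\omega$ therefore gives $c_4=0$. Testing with $\bar\omega^2$ gives $c_5=0$, because $sJ_0=(sJ_1)'$ and so
$$\int_0^kJ_1^2J_0\,s\,ds=\int_0^k\big(J_1^3+sJ_1^2J_1'\big)\,ds=\frac23\int_0^kJ_1^3\,ds>0 .$$
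Testing with $Z_1,Z_2,Z_3$ then gives $c_1=c_2=c_3=0$. ∎

## 3. The moving frame and the leaked vorticity

Write $w(t,z)=\omega(t,X+R_\theta z)=\bar\omega+\eta$. We determine $(X,\theta)$, starting from $(0,0)$, by the conditions
$$\langle w(t),Z_i\rangle=\langle\omega_0,Z_i\rangle,\qquad i=1,2,3. \tag{3.1}$$
The left side is a $C^1$ function of $(t,X,\theta)$. Its derivatives in $X$ along $R_\theta e_1$ and $R_\theta e_2$, and in $\theta$, form the matrix
$$\big(-\langle w,D_jZ_i\rangle\big)_{i,j}=\mathrm{Id}+O(\|\eta\|_2).$$
So the implicit function theorem gives a locally unique $C^1$ solution while $\|\eta\|_2$ is small.

Let $[0,T)$ be the maximal interval on which this solution exists and
$$\|\eta(t)\|_2<\delta_*:=\varepsilon^{3/4}\ell^{-1/4}.$$

In the moving frame, the particle with label $y$ has position $z(t,y)=R_{-\theta}(Y_t(y)-X)$. It satisfies
$$\dot z=V:=U+v,\qquad v=K*\eta-a-\theta'z^\perp,\qquad a=R_{-\theta}X'-e_1. \tag{3.2}$$

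Following Burton, split $w=g+b$, where
$$g(t,z(t,y))=\bar\omega(y),\qquad b(t,z(t,y))=(\omega_0-\bar\omega)(y).$$
Then $g(t)$ is a rearrangement of $\bar\omega$, and $\|b\|_1+\|b\|_2\le\varepsilon$.

**For §§3–6, fix $\tau<T$** and put
$$\delta=\varepsilon+\sup_{[0,\tau]}\|\eta\|_2,\qquad \beta=\delta\sqrt\ell,\qquad \mu=\delta^{4/3}\ell^{1/3}.$$
Since $\varepsilon\le\delta\le2\delta_*$, we have $\mu\le C\varepsilon$ and $\delta^2\le\varepsilon$. Also $\beta$ is as small as we wish when $\varepsilon_0$ is small. No constant below depends on $\tau$.

**Lemma 7.** On $[0,\tau]$,
$$\int_{B^c}|g|+\Big|\int_Bw-\Gamma\Big|\le C\mu,\qquad \int_{B^c}|w|+\Big|\int_Bw\Big|\le C\varepsilon, \tag{3.3}$$
$$|\langle\eta,Z_i\rangle|\le C\varepsilon\qquad(1\le i\le5), \tag{3.4}$$
$$\|\eta\|_1\le C\delta,\qquad \big\||K|*|\eta|\big\|_\infty+|a|+|\theta'|\le C\beta. \tag{3.5}$$

*Proof.* Fix $t$, and let
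$$E=\{y\in B:z(t,y)\notin B\},\qquad E'=\{y\notin B:z(t,y)\in B\}.$$
These sets have equal area. Since $\|g-\bar\omega\|_2\le\delta$,
$$\int_E\bar\omega^2=\int_{B^c}g^2\le\delta^2 .$$
Split $E$ according to whether $|\bar\omega|\le s$, where $s=(\delta^2/\ell)^{1/3}$. By (2.3) and Chebyshev's inequality,
$$\int_{B^c}|g|=\int_E|\bar\omega|\le Cs^2\ell+\frac{\delta^2}{s}\le C\mu,\qquad |E|\le Cs\ell+\frac{\delta^2}{s^2}\le C(\delta\ell)^{2/3}.$$
Cauchy–Schwarz then gives
$$\int_{E\cup E'}|\omega_0-\bar\omega|\le C\varepsilon(\delta\ell)^{1/3}\le C\mu .$$
Since $\int_Bw-\Gamma=\int_{E'}\omega_0-\int_E\omega_0$, the first half of (3.3) follows. The second half follows from it, using $|\Gamma|\le\varepsilon$, $\|b\|_1\le\varepsilon$ and $\mu\le C\varepsilon$.

For $i\le3$, (3.4) follows from (3.1). For $i=4,5$, put $e=g-\bar\omega$, so that $\|e\|_\infty\le C$. The Casimir identities $\int g^j=\int\bar\omega^j$ for $j=2,3$ read
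$$2\langle e,\bar\omega\rangle=-\int e^2,\qquad 3\langle e,\bar\omega^2\rangle=-\int(3\bar\omega+e)e^2 .$$
Both right sides are $O(\delta^2)=O(\varepsilon)$. Since $\eta=e+b$, this proves (3.4).

The bound on $\|\eta\|_1$ follows from (3.3) and Cauchy–Schwarz on $B$. Splitting the convolution at distances $r_0<1$ and $1$ gives
$$|K|*|\eta|\le C\Big(r_0^{1-2/p}\|\eta\|_p+\sqrt{\log(1/r_0)}\,\|\eta\|_2+\|\eta\|_1\Big).$$
Here $\|\eta\|_p\le A+\|\bar\omega\|_p$. Choosing $r_0^{1-2/p}=\varepsilon$ gives the bound $C\beta$.

Finally, differentiate (3.1). With $\lambda=(a_1,a_2,\theta')$, and using $\int\bar\omega\,U\cdot\nabla Z_i=0$, we get
$$\sum_j\lambda_j\langle w,D_jZ_i\rangle=\int\big(\eta U+w\,K*\eta\big)\cdot\nabla Z_i=O(\beta).$$
Hence $|\lambda|\le C\beta$. ∎

In particular, $X'$ and $\theta'$ are bounded on $[0,T)$. If $T$ is finite, the parameters extend continuously to $T$, and maximality gives
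$$T<\infty\quad\Longrightarrow\quad\lim_{t\uparrow T}\|\eta(t)\|_2=\delta_*. \tag{3.6}$$

## 4. Particle paths during a window

Let $\Psi_e=\Psi\mathbf 1_{B^c}$. This function is Lipschitz, because $\Psi$ vanishes on $\partial B$. Fix a smooth radial cutoff $0\le\chi\le1$ with $\chi=1$ for $|z|\le3$ and $\chi=0$ for $|z|\ge4$.

**Lemma 8.** There is a constant $C_1$ with the following property. Let $I\subset[0,\tau]$ be a window, let $z(t)$ be any particle path, and put $h(t)=\Psi_e(z(t))$. Then:

1. $\displaystyle\int_I\mathbf 1_{\{|z|\ge3\}}|z|^{-2}\,dt\le C$.
2. $\displaystyle\Big|\int_I\chi(z)\,h'\,dt\Big|\le C\beta$.
3. During $I$, the particle spends time at most $C\ell$ in $\{|z|\le4,\ |\Psi_e|>C_1\beta\}$.

If the particle lies in $B$ at both endpoints of $I$, the integrals in 1 and 2 vanish.

*Proof.* **Step 1: the particle visits the dipole at most once.** Let $t_0=\min I$, and put
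$$n_\pm=R_{\theta(t_0)}\frac{(1,\pm1)}{\sqrt2},\qquad x(t)=R_{\theta(t)}z(t),\qquad s_\pm=x\cdot n_\pm .$$
By (3.2), $\dot x=R_\theta(K*w-e_1-a)$. By (2.2) and (3.5), whenever $|z|\ge2$,
$$\dot s_\pm\le-\cos\Big(\frac\pi4+\frac1{10}\Big)+\frac14+C\beta\le-\frac13. \tag{4.1}$$

Thus $s_\pm$ has no critical point at which $|s_\pm|\ge2$. It follows that each set $\{t\in I:|s_\pm|\le2\}$ is an interval. So is their intersection
$$I'=\{t\in I:\ |s_+|\le2,\ |s_-|\le2\},$$
which may be empty. On $I'$ we have $|z|\le2\sqrt2<3$, and hence $\chi=1$.

If the particle lies in $B$ at both endpoints of $I$, then $I'=I$ and $h$ vanishes at both endpoints. This proves the last assertion of the lemma.

In general, $I\setminus I'$ consists of at most two intervals. On each of them $|z|>2$, so (4.1) holds. Using $s_+$ as the variable of integration, together with $|z|\ge|s_+|$, proves assertion 1. It also shows that the particle spends time at most $48$ in $\{|z|\le4\}$ during $I\setminus I'$.

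On $\{|z|\le4\}$ we have $|v|\le C\beta$. Outside $\overline B$ we have $h'=v\cdot\nabla\Psi$. Hence $I\setminus I'$ contributes at most $C\beta$ to the integral in assertion 2.

**Step 2: the passage around the disc.** We claim that if $|h|\ge\beta$ on an interval $I''\subset I'$, then
$$\int_{I''}|h'|\,dt\le C_0\beta,\qquad |I''|\le C\ell. \tag{4.2}$$

On $I''$ we have $1<|z|<3$. By (2.2), we can write $F(z(t))=\xi(t)-ih(t)$ with $|\xi|\le4$, and
$$\frac d{dt}F(z)=-|F'|^2+F'v. \tag{4.3}$$

Let $d(\xi)=\operatorname{dist}(\xi,\{-2,2\})$. We use the identity
$$z^2F'(z)^2=(F-2)(F+2).$$
One factor on the right has modulus at least $2$. The other has modulus at least $(d(\xi)^2+\beta^2)^{1/2}$. Therefore
$$|F'|^2\ge\frac{d(\xi)+\beta}{9}.$$

In particular $|F'|\ge\sqrt\beta/3\ge2|v|$, since $\beta$ is small. Then (4.3) gives
$$\dot\xi\le-\tfrac12|F'|^2,\qquad |h'|\le C\beta|F'| .$$
Using $\xi$ as the variable of integration, we obtain
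$$\int_{I''}|h'|\,dt\le C\beta\int_{-4}^4\frac{d\xi}{\sqrt{d(\xi)}},\qquad |I''|\le C\int_{-4}^4\frac{d\xi}{d(\xi)+\beta}.$$
Since $\beta\ge\varepsilon$, this proves (4.2).

**Step 3: conclusion.** Put $C_1=C_0+1$. There are two cases.

- If $|h|\ge\beta$ throughout $I'$, then $h$ oscillates by at most $C_0\beta$ on $I'$, and $|I'|\le C\ell$.
- Otherwise, every component of $\{t\in I':|h|>\beta\}$ has an endpoint at which $|h|=\beta$. By (4.2), $|h|\le C_1\beta$ throughout $I'$.

In both cases $|\int_{I'}h'\,dt|\le C\beta$. Together with Step 1, this proves assertions 2 and 3. ∎

We now sum over particles. Define
$$\Lambda(t)=\int_{|z|\ge3}\frac{|w(t,z)|}{|z|^2}\,dz .$$
Only particles that lie outside $B$ at one of the two endpoints of $I$ contribute to the integrals in assertions 1 and 2. By (3.3), the integral of $|\omega_0|$ over their labels is at most $C\varepsilon$. Fubini's theorem gives, for every window $I\subset[0,\tau]$,
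$$\int_I\Lambda\,dt\le C\varepsilon,\qquad \Big|\int\omega_0(y)\int_I\chi(z)\,\frac{d}{dt}\Psi_e(z)\,dt\,dy\Big|\le C\beta\varepsilon, \tag{4.4}$$
where $z=z(t,y)$.

## 5. The stability estimate

Define
$$\mathcal Q(t)=k^{-2}\|\eta\|_2^2-H(\chi\eta).$$
Since $\mathcal G\in L^2_{\rm loc}$, we have $|\mathcal Q(0)|\le C\varepsilon^2$.

**Lemma 9.** On $[0,\tau]$, $\|\eta\|_2^2\le C\mathcal Q+C\varepsilon\delta$.

*Proof.* Put $\eta^\circ=(\eta-\frac1\pi\int_B\eta)\mathbf 1_B\in L^2_0(B)$. By (3.3), $\|\chi\eta-\eta^\circ\|_1\le C\varepsilon$. By Cauchy–Schwarz, $|\mathcal G*(\chi\eta+\eta^\circ)|\le C\delta$ on $\{|z|\le4\}$. Hence
$$H(\chi\eta)-H(\eta^\circ)=\int(\chi\eta-\eta^\circ)\,\mathcal G*(\chi\eta+\eta^\circ)=O(\varepsilon\delta).$$
Moreover, (3.3) and (3.4) give
$$\|\eta\|_2^2=\|\eta^\circ\|_2^2+\|\eta\|^2_{L^2(B^c)}+O(\varepsilon^2),\qquad \langle\eta^\circ,Z_i\rangle=O(\varepsilon).$$
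Now apply Lemma 6 to $\eta^\circ$. ∎

**Lemma 10.** For every window $[t_0,t_1]\subset[0,\tau]$,
$$|\mathcal Q(t_1)-\mathcal Q(t_0)|\le C\beta\varepsilon .$$

*Proof.* Put $f=\chi w$ and $f^{\rm out}=(1-\chi)w$. By (2.4),
$$H(f)=k^{-2}\|\bar\omega\|_2^2+2\int\chi\Psi\eta+H(\chi\eta).$$
Since $\bar\omega=k^2\Psi\mathbf 1_B$, we also have
$$k^{-2}\|w\|_2^2=k^{-2}\|\bar\omega\|_2^2+2\int_B\Psi\eta+k^{-2}\|\eta\|_2^2 .$$
Subtracting, and using conservation of $\|w\|_2$, gives
$$\mathcal Q=k^{-2}\|\omega_0\|_2^2-H(f)+2\int\chi\Psi_e\,w. \tag{5.1}$$

Write $H(f)$ as a double integral over particle labels and differentiate. This is legitimate because distinct paths never meet, $w$ is bounded, $V$ is bounded on the support of $\chi$, and $\nabla\mathcal G\in L^1_{\rm loc}$. We find that $H(f)$ is absolutely continuous, with
$$\frac12\frac d{dt}H(f)=\int w\,\Phi_f\,V\cdot\nabla\chi+\int f\,V\cdot\nabla\Phi_f. \tag{5.2}$$

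Write $\Phi_f=\Psi+\phi$, where $\phi=\mathcal G*(\chi\eta)$. On $\{|z|\le4\}$ we have $|\phi|\le C\delta$, and $|\nabla\phi|\le C\beta$ by (3.5). Since $\nabla\chi$ is supported in $\{3\le|z|\le4\}$, the first term of (5.2) equals
$$\int w\,\Psi_e\,V\cdot\nabla\chi+O(\delta\Lambda).$$

For the second term, note that
$$V=K*f+K*f^{\rm out}-(e_1+a)-\theta'z^\perp .$$
By (2.5), only $K*f^{\rm out}$ contributes. Next write
$$f\nabla\Phi_f=\nabla\Big(\frac{\bar\omega^2}{2k^2}\Big)+\rho,\qquad \rho=\chi\eta\,\nabla\Phi_f+\bar\omega\,\nabla\phi .$$
The gradient term is orthogonal to the divergence-free field $K*f^{\rm out}$. The remainder $\rho$ is supported in $\{|z|\le4\}$ and satisfies $|\rho|\le C|\eta|+C\beta\mathbf 1_B$. It has integral zero by (2.5). Consequently
$$\Big|\int K(z-z')\cdot\rho(z)\,dz\Big|\le\frac{C\beta}{|z'|^2}\qquad\text{for }|z'|\ge3 .$$
For $|z'|\le8$ this follows from (3.5). For $|z'|\ge8$, subtract $K(-z')$ from the kernel and use $\|\rho\|_1\le C\beta$.

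Integrating against $f^{\rm out}(z')$ shows that the second term of (5.2) is $O(\beta\Lambda)$. Thus
$$\frac12\frac d{dt}H(f)=\int\omega_0(y)\,\Psi_e(z)\,\frac d{dt}\chi(z)\,dy+O(\beta\Lambda).$$

The last term of (5.1) equals $2\int\omega_0(y)\chi(z)\Psi_e(z)\,dy$. When we differentiate (5.1), the terms containing $\frac d{dt}\chi(z)$ therefore cancel. This leaves
$$\mathcal Q(t_1)-\mathcal Q(t_0)=2\int\omega_0(y)\int_{t_0}^{t_1}\chi(z)\frac d{dt}\Psi_e(z)\,dt\,dy+O\Big(\beta\int_{t_0}^{t_1}\Lambda\,dt\Big).$$
Both terms are $O(\beta\varepsilon)$ by (4.4). ∎

**Proof of Theorem 1(a) and (d).** Every interval $[0,t]$ with $t\le\tau$ can be divided into at most $N(\tau)$ windows. Lemmas 9 and 10 give
$$\delta^2\le C\varepsilon\delta+C\beta\varepsilon N(\tau)\le C\,\delta\,\varepsilon\sqrt\ell\,N(\tau).$$
Hence
$$\delta\le C\varepsilon\sqrt\ell\,N(\tau). \tag{5.3}$$
Since $\tau<T$ was arbitrary, (a) follows from (5.3) and (3.5).

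If $T<\infty$, then (3.6) and (5.3) give, for $\tau$ near $T$,
$$N(\tau)\ge\frac{c\,\delta_*}{\varepsilon\sqrt\ell}=c\,\varepsilon^{-1/4}\ell^{-3/4}.$$
This is (d). ∎

## 6. The turning law

The bound $|\theta'|\le C\beta$ is too weak for (b) and (c). We use instead the direction of the local impulse. With $f=\chi w$ as before, put
$$q(t)=\int f\,dz,\qquad M(t)=R_\theta\int z\,f\,dz .$$
By (3.3), $|q|\le C\varepsilon$. By (2.1), $M=R_\theta(2\pi e_2+O(\delta))$. So we can write $M=|M|R_\vartheta e_2$, with $\vartheta\in C^1$ and
$$|\vartheta-\theta|+\big||M|-2\pi\big|\le C\delta. \tag{6.1}$$

Differentiating along particle paths gives
$$R_{-\theta}M'=\int f\,(K*w-e_1-a)+\int z\,w\,V\cdot\nabla\chi .$$
The last integral is $O(\Lambda)$. By antisymmetry of $K$,
$$\int f\,K*w=-\int f^{\rm out}\,K*f .$$
For $|z|\ge3$ we have $|K*f(z)|\le C|q|+C|z|^{-2}$. As before, this follows from (3.5) when $|z|\le8$, and by expanding the kernel when $|z|\ge8$. Since $\|f^{\rm out}\|_1\le C\varepsilon$, we conclude that
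$$M'=-q\,R_\theta e_1+O(\varepsilon\beta+\Lambda).$$
Now $\vartheta'=-M'\cdot R_\vartheta e_1/|M|$. Using (6.1), we obtain
$$\vartheta'=\frac q{2\pi}+O(\varepsilon\beta+\Lambda). \tag{6.2}$$

**Proof of Theorem 1(c).** By (3.3), $\Lambda\le C\varepsilon$, so $|\vartheta'|\le C\varepsilon$. By (6.1),
$$|\theta(t)-\theta(t')|\le C\delta+C\varepsilon|t-t'|\qquad\text{on }[0,\tau].$$
Every subinterval of length at most $c/\varepsilon$ is therefore a window. ∎

**Proof of Theorem 1(b).** By (3.3),
$$|q-\Gamma|\le C\mu+\int_{1\le|z|\le4}|b|\,dz .$$
Split this annulus according to whether $|\Psi|\le C_1\beta$.

The first part has area at most $C\beta\ell$, by (2.3). Its contribution is therefore at most
$$C\varepsilon(\beta\ell)^{1/2}\le C\delta^{3/2}\ell^{3/4}\le C\mu .$$

By assertion 3 of Lemma 8, each particle spends time at most $C\ell$ per window in the second part. Its contribution, integrated over a window, is at most $C\ell\|\omega_0-\bar\omega\|_1\le C\varepsilon\ell$.

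Now integrate (6.2) over $[0,\tau]$. Using (4.4), (6.1) and $\varepsilon\beta\le\mu$, we get
$$\Big|\theta(\tau)-\frac{\Gamma\tau}{2\pi}\Big|\le C\big(\delta+\mu\tau+\varepsilon\ell N(\tau)\big).$$
By (5.3), $\delta\le C\varepsilon\ell N(\tau)$ and $\mu\le C\ell(\varepsilon N(\tau))^{4/3}$. This proves (b) and completes the proof of Theorem 1. ∎

## 7. Proofs of the corollaries

**Corollary 2.** Parts (c) and (d) give $T>c\,\varepsilon^{-5/4}\ell^{-3/4}$. Parts (a) and (c) then give the first estimate.

Suppose $\Gamma=0$. As long as $|\theta|\le1/20$, we have $N=1$. On that time interval (b) gives
$$|\theta(t)|\le C\ell(\varepsilon+\varepsilon^{4/3}t)\le\frac1{40}\qquad\text{for }t\le c\,\varepsilon^{-4/3}\ell^{-1}.$$
By (d), a finite $T$ cannot be reached while $N=1$. By continuity, $N=1$ on the whole stated interval, and (a) applies. ∎

**Corollary 3.** Apply Theorem 1 with $\varepsilon=s(\|\zeta\|_1+\|\zeta\|_2)$, $p=\infty$ and $A=\|\bar\omega\|_\infty+1$. Here $\Gamma=s\gamma$. For $t$ in a bounded set and $s$ small, we have $t/s<T$, and $N(t/s)$ is bounded by (c). Parts (a) and (b) give
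$$\|\eta(t/s)\|_2=O(s\sqrt\ell),\qquad \theta(t/s)=\frac{\gamma t}{2\pi}+O(s^{1/3}\ell),\qquad X'(t/s)=R_{\theta(t/s)}e_1+O(s\ell).$$
Integrating the last relation gives the limit of $sX(t/s)$. ∎

**Corollary 4.** Let $\sigma(x_1,x_2)=(x_1,-x_2)$. By uniqueness, $\omega(t)$ stays odd in $x_2$. Replacing $(X,\theta)$ by $(\sigma X,-\theta)$ then replaces $w$ by $-w\circ\sigma$. This preserves (3.1), because $Z_1$ is odd, $Z_2$ and $Z_3$ are even, and $\langle\omega_0,Z_2\rangle=\langle\omega_0,Z_3\rangle=0$.

Local uniqueness of the parameters gives $X_2\equiv0$ and $\theta\equiv0$. Hence $N\equiv1$. Part (d) gives $T=\infty$, and part (a) gives the estimates. ∎
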